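\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\Q{\mathbb Q}
\newcommand\g{\mathfrak g}
\newcommand\n{\mathfrak n}
\newcommand\z{\mathfrak z}
\newcommand\s{\mathfrak s}
\newcommand\rr{\mathfrak r}
\newcommand\ta{\mathfrak t}
\newcommand\fa{\mathfrak a}
\newcommand\gl{\mathfrak{gl}}
\renewcommand\k{\mathrm k}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\alt{\mathrm{alt}}

\begin{document}

\title[The exponent in Ado's Theorem]{The exponent in Ado's Theorem for a given nilpotency class}
\author{Claude}
\date{Autonomous unpublished manuscript}

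\begin{abstract}
Let $\mu(\g)$ be the least dimension of a faithful representation of a Lie algebra $\g$ of dimension $n$ in characteristic zero. For $p$-step nilpotent Lie algebras, and for their semidirect products with reductive algebras acting semisimply, we lower the classical bound $O(n^p)$ to $O(n^{\lfloor 2(p+1)/5\rfloor})$. We also construct solvable algebras of this kind for which $\mu$ has order at least $n^{\lfloor (p+1)/3\rfloor}$. When the center is one-dimensional we obtain the exact exponent for all $p\le 9$; in particular, a linear bound holds if and only if $p\le4$. The same method gives a polynomial bound whenever the derived algebra of the radical has bounded nilpotency class.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

We work over a field $\k$ of characteristic zero, and Lie algebras are assumed to have finite dimension. We say that $\g$ is of \emph{type $p$} if $\g=\rr\ltimes\n$, where $\n$ is at most $p$-step nilpotent, $\rr$ is reductive, and $\n$ is a semisimple $\rr$-module. The $p$-step nilpotent Lie algebras are of type $p$, and so is the Lie algebra of any linear algebraic group whose unipotent radical has class $p$.

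By Ado's Theorem, the number
\[
\mu(\g)=\min\{\dim V: V\text{ is a faithful $\g$-module}\}
\]
is finite. The main problem about it is to find how fast it can grow with $n=\dim\g$. This problem arises in the construction of matrix representations \cite{BEdG,dG}, in the theory of polycyclic groups \cite{Se}, and in Milnor's question on affine manifolds \cite{Mi}.

For $p$-step nilpotent Lie algebras, the upper bounds of Birkhoff \cite{Bi}, Reed \cite{Re} and de Graaf \cite{dG} all have order $n^p$. Refinements are given in \cite{Bu,BM}. Moens \cite{Mo} proved that $\mu(\g)=O(n^{p+e})$ if the radical of $\g$ contains a $p$-step nilpotent ideal of $\g$ with codimension $e$.

The published lower bounds are much smaller. Benoist \cite{Be} found nilpotent Lie algebras with $\mu>n+1$. Cagliero and Rojas \cite{CR1} proved a general lower bound of order $\sqrt n$, and they pointed to a polynomial upper bound, at least on a wide class of algebras, as a major goal. Later they observed that all the evidence was compatible with a linear bound \cite{CR2}.

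In this paper we locate the correct exponent for algebras of type $p$, up to a factor that tends to $6/5$. The constants $C_p$ and $c_p$ below are positive and depend only on $p$.

\begin{theorem}\label{thm.upper}
Let $\g$ be a Lie algebra of type $p\ge3$ and dimension $n$, and let $\z$ be its center. Then
\[
\mu(\g)\le C_p\,n^{\lfloor 2(p+1)/5\rfloor}
\qquad\text{and}\qquad
\mu(\g)\le C_p\,(1+\dim\z)\,n^{\lfloor 2p/5\rfloor}.
\]
\end{theorem}

\begin{theorem}\label{thm.lower}
Let $p\ge2$. For every sufficiently large $n$ there is a solvable Lie algebra $\g$ of type $p$, with $\dim\g\le n$ and one-dimensional center, such that
\[
\mu(\g)\ge c_p\,n^{\lfloor (p+1)/3\rfloor}.
\]
\end{theorem}

In several cases the two exponents coincide.

\begin{corollary}\label{cor.exact}
The maximum of $\mu$ on the Lie algebras of type $p$ with dimension at most $n$ and one-dimensional center has exact order $n^q$ in the following cases:
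\[
\begin{array}{c|c|c|c|c|c|c}
p&2,\,3,\,4&5,\,6,\,7&8,\,9&11,\,12&14&17\\ \hline
q&1&2&3&4&5&6
\end{array}
\]
In particular, this maximum is $O(n)$ if and only if $p\le4$. For $p=2,3,5,6,8,11$ the order remains the same if the condition on the center is removed.
\end{corollary}

For the other values of $p$ we do not determine the exponent. We also stress that the algebras in Theorem \ref{thm.lower} are not nilpotent.

The proof of Theorem \ref{thm.upper} also gives a polynomial bound on a wide class, in which neither the nilpotency class of the nilradical nor the codimension in Moens' theorem is bounded. For $p=1$ this class contains all metabelian Lie algebras.

\begin{theorem}\label{thm.wide}
Assume that $\k$ is algebraically closed. Let $\g$ be any Lie algebra of dimension $n$ and let $\s$ be its radical. If $[\s,\s]$ is at most $p$-step nilpotent, then $\mu(\g)\le C_p\,n^{C_p}$.
\end{theorem}

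In \S\ref{sec.maps} we construct a polynomial map on a unipotent group whose translates span a small space, and we deduce Theorem \ref{thm.upper}. In \S\ref{sec.identity} we prove an identity in an enveloping algebra that reduces Theorem \ref{thm.lower} to the existence of a certain cyclic cocycle, and we pose a question. Theorem \ref{thm.wide} and a consequence for groups are given in \S\ref{sec.applications}. The cocycle is constructed in \S\ref{sec.cocycle}.

\section{Polynomial maps of small size associated to a filtration}\label{sec.maps}

A positively graded Lie algebra has a faithful representation of dimension $n+1$, given by its Euler derivation (compare \cite{Sc}). A filtered Lie algebra has only an approximate Euler derivation, and we will correct the error one degree at a time. The procedure is inspired by Goodwillie's treatment of nilpotent ideals in cyclic homology \cite{Go}. As in \cite{Ni,BEdG}, the resulting module is spanned by translates of polynomial functions.

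All functions, forms and vector fields in this section are polynomial.

\begin{definition}
Let $\alpha$ be a vector valued differential form on a unipotent group. Its \emph{size} $|\alpha|$ is the dimension of the span of the left translates of all the scalar components of $\alpha$. The size $|Y|$ of a vector field $Y$ is the dimension of the span of its left translates.
\end{definition}

\begin{lemma}\label{lemma.size}
Size has the following properties.
\begin{enumerate}[(1)]
\item It is subadditive. It does not increase under $d$, under linear maps of the values, or under automorphisms of the group. For a function $f$ we have $|f|\le|df|+1$.
\item $|\iota_Y\alpha|\le|Y|\,|\alpha|$ and $|L_Y\alpha|\le2|Y|\,|\alpha|$.
\item Let $f$ be a function with values in the Lie algebra of the group, and let $Y$ be the vector field whose left trivialization is $g\mapsto f(g^{-1})$. Then $|Y|=|f|$.
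\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. Part (2) holds because contraction is bilinear and commutes with translations, and $L_Y=d\iota_Y+\iota_Yd$. For (3), consider the matrix with entries $\lambda(f(h^{-1}g^{-1}))$, whose rows are indexed by group elements $g$ and whose columns are indexed by pairs $(\lambda,h)$, with $\lambda$ a linear functional. Its row rank is $|Y|$ and its column rank is $|f|$.
\end{proof}

Let $\n$ be a nilpotent Lie algebra of dimension at most $n$, on which a Lie algebra $\rr$ acts semisimply by derivations. Let
\[
0=\n_{p+1}\subset\n_p\subset\dots\subset\n_1\subset\n_0=\n
\]
be an $\rr$-stable filtration with $[\n_i,\n_j]\subset\n_{i+j}$ and $[\n,\n]\subset\n_1$. We choose $\rr$-stable complements $\n_i=\fa_i\oplus\n_{i+1}$, and we let $E$ be the linear map that acts on $\fa_i$ as multiplication by $i$. Consider the graded Lie algebra
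\[
\tilde\n=\bigoplus_{i=0}^p\n_it^i\subset\n[t],
\]
where \emph{the summand $i=0$ is omitted if $\n_1=\n$}. Let $\tilde E$ be its Euler derivation. Setting $t=1$ gives a surjective homomorphism $\pi:\tilde\n\to\n$. Let $\sigma:\n_1\to\tilde\n$ be the linear map that sends $X\in\fa_i$ to $Xt^i$.

Let $N$ and $\tilde N$ be the corresponding unipotent groups. We regard forms on $N$ as forms on $\tilde N$ by means of $\pi$, which does not change their size. The automorphisms $\delta_s=s^{\tilde E}$ of $\tilde N$ grade the forms by non-negative \emph{weights}. Let $Y_0$ be the vector field that generates them, so that $L_{Y_0}$ multiplies each homogeneous form by its weight. An $\n_1$-valued form on $\tilde N$ has \emph{defect} $d$ if its $\fa_i$-component has weight $i-d$ for all $i$. It has \emph{positive defect} if it is a sum of forms of defects $1,\dots,p$. In that case, interpolation in $s$ shows that its part $\alpha_d$ of defect $d$ satisfies
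\begin{equation}\label{eq.parts}
|\alpha_d|\le(p+1)\,|\alpha|.
\end{equation}

The right trivialization $\xi:\tilde N\to\tilde\n$ of $Y_0$ satisfies
\[
\xi(gh)=\xi(g)+\Ad_g\xi(h),\qquad
\xi(\exp X)=\sum_{m\ge0}\frac{(\ad X)^m\tilde EX}{(m+1)!},
\]
and the left trivialization of $Y_0$ is $-\xi(g^{-1})$. Hence $|Y_0|=|\xi|\le1+(p+1)n$. From now on, $C$ denotes a constant that depends only on $p$.

\begin{theorem}\label{thm.map}
There is an $\rr$-equivariant map $\eta:N\to\n_1$, with differential $E$ at the identity, such that on $\tilde N$
\begin{equation}\label{eq.eta}
\eta=\pi\xi+\zeta_1+\dots+\zeta_p,\qquad\text{$\zeta_d$ of defect $d$},
\end{equation}
and $|\zeta_d|\le Cn^{e_d}$. The exponents $e_d$ depend only on $p$ and $d$. If $\n_1=\n$, then we may take $e_d=2d$.
\end{theorem}

\begin{proof}
Call a map $\eta:N\to\n_1$ \emph{admissible} if $\eta(1)=0$ and \eqref{eq.eta} holds. We have $(E\pi-\pi\tilde E)(\n_it^i)\subset\n_{i+1}$, and therefore
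\[
\exp X\mapsto\sum_{m\ge0}\frac{(\ad X)^mEX}{(m+1)!}
\]
is admissible. Let $\vartheta$ be the left invariant Maurer--Cartan form of $N$ and put
\[
\alpha=\Ad_g(E\vartheta),\qquad\Omega=d\alpha.
\]
Similarly, $d(\pi\xi)=\Ad_{\pi g}(\pi\tilde E\tilde\vartheta)$. The part of weight $w$ of $\Ad_{\pi g}$ maps $\n_i$ into $\n_{i+w}$. So, by the same inclusion, $\alpha-d(\pi\xi)$ has positive defect, and hence so does $\Omega$. A left translation changes each of $\alpha$, $d(\pi\xi)$ and $\Omega$ by a linear map of the values. Thus each of them has size at most $n$.

We now describe a procedure that turns an admissible $\eta$ into a new admissible map $\eta'$.

\smallskip
(i) For $d\ge1$, let $Y_d$ be the vector field on $\tilde N$ with left trivialization $-\sigma\zeta_d(g^{-1})$. Then $|Y_d|=|\zeta_d|$, and both $\iota_{Y_d}$ and $L_{Y_d}$ lower weights by $d$. Put $Y=Y_0+\dots+Y_p$. The image under $\pi$ of the left trivialization of $Y$ is $-\eta(\pi g^{-1})$. Hence $Y$ projects to a vector field on $N$ that vanishes at $1$, and the operators $\iota_Y$ and $L=L_Y$ preserve the forms on $N$.

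\smallskip
(ii) The forms of weight zero are pulled back by $\delta_0$, and $Y$ is tangent to the fibers of $\delta_0$. So they are annihilated by $\iota_Y$ and by $L$. Write $L=L_{Y_0}+L'$, where $L'$ lowers weights. On the forms of weight at most $p$ we have $\prod_{i=0}^p(L-i)=0$. Thus $L$ is diagonalizable there, and its kernel consists of the forms of weight zero. It follows that
\[
\Omega=\Omega'+L\psi=\Omega'+d\iota_Y\psi,
\]
where $\Omega'$ has weight zero, and $\Omega'$ and $\psi$ are obtained by applying polynomials in $L$ to $\Omega$. In particular, both are closed forms on $N$.

\smallskip
(iii) The form $\Omega'$ comes from the vector group $N/\exp\n_1$. Indeed, for $X\in\n_1$ the left invariant vector field of $Xt$ projects to that of $X$, and its contraction and Lie derivative annihilate all forms of weight zero. Let $\gamma$ be the primitive of $\Omega'$ given by the radial homotopy of this vector group. If $\n_1=\n$, then $\Omega'=\gamma=0$.

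\smallskip
(iv) The form $\alpha-\iota_Y\psi-\gamma$ on $N$ is closed. Let $\eta'$ be its primitive with $\eta'(1)=0$. The differential of $\eta'$ at $1$ is $E$, since $\iota_Y\psi$ and $\gamma$ vanish there.

\smallskip
We next estimate sizes. Let $G$ be the inverse of $L_{Y_0}$ in positive weights and zero in weight zero, and let
\[
\Phi=\sum_{m\ge0}(-L'G)^m\Omega .
\]
This finite sum has positive defect. If $\Phi'$ is its part of weight zero, then $\Omega=\Phi'+LG\Phi$. Comparing with (ii), we get $\Omega'=\Phi'$ and $\psi-G\Phi\in\ker L$. Therefore
\begin{equation}\label{eq.new}
d(\eta'-\pi\xi)=\big(\alpha-d(\pi\xi)\big)-\iota_YG\Phi-\gamma .
\end{equation}
The right hand side has positive defect, so $\eta'$ is admissible. We write $\zeta'_d$ for its parts in \eqref{eq.eta}.

Assume that $|\zeta_i|\le Cn^{e_i}$ for all $i<d$. The part $\Phi_d$ is a signed sum of the forms
\[
L_{Y_{d_1}}G\cdots L_{Y_{d_m}}G\,\Omega_{d_0},\qquad d_0+\dots+d_m=d,\quad d_i\ge1.
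\]
On a form of a given defect, $G$ acts as a linear map of the values. By Lemma \ref{lemma.size} and \eqref{eq.parts}, the displayed form has size at most $Cn^{1+e_{d_1}+\dots+e_{d_m}}$. The part of defect $d$ of $\iota_YG\Phi$ is
\[
\iota_{Y_0}G\Phi_d+\sum_{0<i<d}\iota_{Y_i}G\Phi_{d-i}.
\]

If $\n_1=\n$ and $e_i=2i$, we obtain $|\Phi_j|\le Cn^{2j-1}$ for $j\le d$. Then \eqref{eq.new} gives $|\zeta'_d|\le Cn^{2d}$.

In general we must also bound $\gamma_d$, the radial primitive of $\Omega'_d$. The form $\Omega'_d$ is the $\fa_d$-component of $\Phi_d$; let $D\le|\Phi_d|$ be its size. Its coefficients have degree less than $D$. Hence $\gamma_d$ is the contraction of the radial vector field with a linear combination of $D$ dilates of $\Omega'_d$, and $|\gamma_d|\le(n+1)D^2$. Thus $|\zeta'_d|\le Cn^{e_d}$ for an exponent $e_d$ determined by $e_1,\dots,e_{d-1}$.

Consequently, after $d$ repetitions of the procedure the required bounds hold in defects $1,\dots,d$, and $p$ repetitions suffice. The initial map and all the steps are equivariant under the algebraic group of automorphisms of $\n$ that commute with $E$. Its Lie algebra contains the image of $\rr$, so the final map is $\rr$-equivariant.
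\end{proof}

The Lie algebra $\rr\ltimes\n$ acts on $\k[N]$, with $\n$ acting by infinitesimal left translations. For an $\rr$-stable subspace $\Lambda\subset\n_1^*$, the left translates of the functions $\lambda\circ\eta$, $\lambda\in\Lambda$, span a submodule $V_\Lambda$. Evaluating derivatives at the identity, we see that
\begin{equation}\label{eq.faithful}
X\in\n_1,\quad XV_\Lambda=0\quad\Longrightarrow\quad\lambda(EX)=0\text{ for all }\lambda\in\Lambda.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.upper}]
We use the lower central series, so that $\n_1=\n$ and $E$ is invertible. The reductive algebra $\rr$ has a faithful module of dimension $\dim\rr$. The sum of this module and the adjoint module of $\g$ has kernel $\z\cap\n$. The space $E(\z\cap\n)$ consists of $\rr$-invariants. Hence it is separated by a space $\Lambda$ of $\rr$-invariant functionals, of dimension $s\le\dim\z$. By \eqref{eq.faithful},
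\[
\mu(\g)\le2n+\dim V_\Lambda\le Cn+D_1+\dots+D_p,
\]
where $D_d$ is the dimension of the $\tilde\n$-module generated by $\Lambda\circ\zeta_d$.

Theorem \ref{thm.map} gives $D_d\le Cn^{2d}$. For a second estimate, note that the functions in $\Lambda\circ\zeta_d$ have weight at most $p-d$. The elements of $U(\tilde\n)$ of degree at most $l$ form a space of dimension at most $Cn^l$, and so do the polynomials of weight at most $l$. Elements of higher degree lower the weight by at least $l+1$. Hence
\begin{equation}\label{eq.second}
D_d\le C\big(s\,n^l+n^{p-d-l-1}\big)\qquad\text{for all }l\ge0.
\end{equation}

Let $e=\lfloor2p/5\rfloor$, so that $2p\le5e+4$. If $2d\le e$, we use the first estimate. Otherwise $p-d\le2e+1$, and \eqref{eq.second} with $l=e$ gives $D_d\le C(s+1)n^e$. This proves the second inequality of the theorem.

Now let $e=\lfloor2(p+1)/5\rfloor$. If $2d>e$, then $p-d\le2e$. Since $s\le n$, the choice $l=e-1$ gives $D_d\le Cn^e$. This proves the first inequality.
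\end{proof}

\section{An identity in the enveloping algebra leading to a lower bound for \texorpdfstring{$\mu$}{mu}}\label{sec.identity}

We first recall some notation from \cite{L}. The normalized Hochschild complex $C(R)$ of a unital associative algebra $R$ is spanned in degree $m$ by the chains $a_0[a_1|\dots|a_m]$, with $a_0\in R$ and $a_1,\dots,a_m\in R/\k$. It carries the anticommuting differentials
\begin{align*}
b(a_0[a_1|\dots|a_m])&=\sum_{l=0}^m(-1)^l\,d_l(a_0[a_1|\dots|a_m]),\\
B(a_0[a_1|\dots|a_m])&=\sum_{l=0}^m(-1)^{ml}\,1[a_l|\dots|a_m|a_0|\dots|a_{l-1}].
\end{align*}
Here $d_l$ multiplies $a_l$ by $a_{l+1}$ if $l<m$, and $d_m$ gives $a_ma_0[a_1|\dots|a_{m-1}]$. A graded space with two such differentials is a \emph{mixed complex}. A \emph{cyclic cycle of degree $2q-1$} in a mixed complex is a sequence $(T_1,\dots,T_q)$, with $T_m$ of degree $2m-1$, such that
\[
bT_1=0\qquad\text{and}\qquad bT_{m+1}+BT_m=0\quad\text{for }1\le m<q.
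\]

Let $A$ be a finite dimensional nilpotent associative algebra and let $A^+=\k\oplus A$. A \emph{cyclic cocycle} on $A$ is a skew-symmetric bilinear form $\omega$ such that
\[
\omega(a_0a_1,a_2)-\omega(a_0,a_1a_2)+\omega(a_2a_0,a_1)=0.
\]
We evaluate it on chains by $\omega(a_0[a_1])=\omega(a_0,a_1)$ and $\omega(1[a_1])=0$. As in \cite{KL}, it defines a central extension $\n_r=\gl_r(A)\oplus\k z$, with
\[
[X\otimes a,X'\otimes a']=XX'\otimes aa'-X'X\otimes a'a+\operatorname{tr}(XX')\,\omega(a,a')\,z.
\]
If $A^p=0$, then $\n_r$ is at most $p$-step nilpotent. The algebra $\ta$ of diagonal matrices in $\gl_r(\k)$ acts on $\n_r$, annihilating $z$. Thus $\g_r=\ta\ltimes\n_r$ is solvable and of type $p$.

\begin{theorem}\label{thm.identity}
Assume that there is a cyclic cycle $(T_1,\dots,T_q)$ in $C(A^+)$ with $\omega(T_1)\ne0$. Then every $\g_r$-module $V$ on which $z$ acts non-trivially satisfies
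\[
\dim V\ge\binom r{2q}.
\]
\end{theorem}

\begin{proof}
We use cycles of matrix units, as in the Loday--Quillen--Tsygan theorem \cite{LQ}, but we multiply them in $U(\n_r)$. Fix $I\subset\{1,\dots,r\}$ with $2q$ elements. Given $2\le m\le2q$, elements $a_0,\dots,a_{m-1}\in A$ and distinct $i_0,\dots,i_{m-1}\in I$, put
\[
X_l=E_{i_li_{l+1}}\otimes a_l\qquad(l\text{ modulo }m).
\]
Let $\epsilon=(\epsilon_0,\dots,\epsilon_{m-1})$ be a non-constant sequence of signs. We can order the $X_l$ so that $X_l$ precedes $X_{l+1}$ exactly when $\epsilon_l=+$. Their product does not depend on the chosen order, because non-neighbors commute. Let $F(a;\epsilon)\in U(\n_r)$ be the average of this product over all choices of the indices. It is invariant under simultaneous rotation of $a$ and $\epsilon$.

Let $\epsilon'$ be non-constant, and let $\epsilon^\pm$ be obtained from it by inserting the sign $\pm$ in position $l$. For $m\ge3$ we have $[X_l,X_{l+1}]=E_{i_li_{l+2}}\otimes a_la_{l+1}$. Hence
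\begin{equation}\label{eq.skein}
F(a;\epsilon^+)-F(a;\epsilon^-)=F(d_la;\epsilon').
\end{equation}

Write $\alt=(+,-,+,\dots)$ for the alternating sequence of any length, and define
\begin{align*}
c_m(a_0,\dots,a_{2m-1})&=F(a;\alt)-F(a;-\alt),&&1\le m\le q,\\
\varphi_m(a_0,\dots,a_{2m})&=\tfrac12\big(F(a;\alt)+F(a;-\alt)\big),&&1\le m<q.
\end{align*}
Let $\varphi_0(a)$ be the average of $E_{ii}\otimes a$ over $i\in I$. We regard these as functions on the chains with $a_0\in A$. Note that $c_m$ changes sign under rotation. We claim that
\begin{gather}
\varphi_0\circ b=c_1-\omega\, z,\qquad\varphi_m\circ b=c_{m+1}\quad(1\le m<q),\label{eq.b}\\
\varphi_m(a_0,\dots,a_{2m})-\varphi_m(a_1,\dots,a_{2m},a_0)=-\tfrac12c_m(d_0a)\quad(1\le m<q).\label{eq.rot}
\end{gather}

The first equality is the definition of the bracket. For the second, let $a$ have $2m+2$ entries. Start from $-\alt$ and reverse the signs in positions $0,1,\dots,2m+1$, one at a time, arriving at $\alt$. By \eqref{eq.skein}, reversing position $l$ changes $F$ by $(-1)^lF(d_la;\alt)$. So $c_{m+1}(a)=\sum_l(-1)^lF(d_la;\alt)$. Starting from $\alt$ gives the same formula with $-\alt$, and \eqref{eq.b} follows. To obtain \eqref{eq.rot}, reverse the sign in position $0$ in both terms of $\varphi_m(a)$ and apply \eqref{eq.skein}.

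By \eqref{eq.b}, $c_m\circ b=0$ on the chains with $a_0\in A$. We extend our functions to $C(A^+)$ by $\varphi_0(1)=0$ and
\[
c_m(1[a_1|\dots|a_{2m-1}])=0,\qquad\varphi_m(1[a_1|\dots|a_{2m}])=-\tfrac12c_m(a_1,\dots,a_{2m}).
\]
Then \eqref{eq.b} remains true. This is clear for $m=0$. For $m\ge1$, evaluate $\varphi_m$ on $b(1[a_0|\dots|a_{2m}])$. The first and last terms contribute $\frac12c_m(d_{2m}a)$, by \eqref{eq.rot}. The remaining terms contribute $-\frac12c_m(d_{2m}a)$, because $c_m\circ b=0$.

The rotation rule for $c_m$ gives $\varphi_m\circ B=-m\,c_m$. Therefore
\[
c_{m+1}(T_{m+1})=\varphi_m(bT_{m+1})=-\varphi_m(BT_m)=m\,c_m(T_m).
\]
Since $c_1(T_1)=\omega(T_1)z$, we arrive at the identity
\begin{equation}\label{eq.identity}
c_q(T_q)=(q-1)!\;\omega(T_1)\,z\qquad\text{in }U(\n_r).
\end{equation}

The left hand side is a linear combination of commutators
\[
[X_0X_2\cdots X_{2q-2},\;X_1X_3\cdots X_{2q-1}].
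\]
Each of the two products has a $\ta$-weight of the form $\sum_{i\in I}\pm\varepsilon_i$, where the $\varepsilon_i$ are the coordinates of $\ta$. We may assume that $V$ has finite dimension and that $\k$ is algebraically closed. Choose a generalized weight space $V_\nu$ of $\ta$ with $zV_\nu\ne0$. By \eqref{eq.identity}, one of these products does not annihilate $V_\nu$. So, for every $I$, the module $V$ has a weight of the form $\nu+\sum_{i\in I}\pm\varepsilon_i$. Different sets $I$ give different weights.
\end{proof}

It remains to find such a cycle in an algebra of small nilpotency index. This is done in \S\ref{sec.cocycle}, where we prove the following result.

\begin{proposition}\label{prop.cocycle}
For every $q\ge1$ there are a finite dimensional $\Q$-algebra $A$ with $A^{3q-1}=0$, a cyclic cocycle $\omega$ on $A$, and a cyclic cycle $(T_1,\dots,T_q)$ in $C(A^+)$ such that $\omega(T_1)\ne0$.
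\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.lower}]
Apply the proposition with $q=\lfloor(p+1)/3\rfloor$ and extend scalars to $\k$. Let $r$ be maximal with $\dim\g_r=r^2\dim A+r+1\le n$. Let $\g$ be the quotient of $\g_r$ by an ideal that is maximal among those not containing $z$. Then $z$ spans the center of $\g$. The algebra $\g$ is of type $p$, since the image of $\n_r$ has a complement inside the image of $\ta$. By Theorem \ref{thm.identity}, $\mu(\g)\ge\binom r{2q}\ge c_pn^q$ for large $n$.
\end{proof}

Corollary \ref{cor.exact} follows by comparing the exponents in Theorems \ref{thm.upper} and \ref{thm.lower}, an algebra of type $2$ being also of type $3$.

\medskip
\noindent\textbf{Question.} For algebras of type $p$ with one-dimensional center, is $\lfloor(p+1)/3\rfloor$ the exact exponent for all $p\ge2$? The first case we cannot decide is $p=10$. Can this exponent be reached by nilpotent Lie algebras? The identity \eqref{eq.identity} holds in $U(\n_r)$, and $\ta$ is used only to count weights.

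\section{Some applications}\label{sec.applications}

\begin{enumerate}[(1)]
\item Let $\Gamma$ be a finitely generated torsion-free nilpotent group of class at most $p$, with $p\ge3$, and of Hirsch length $n$. Apply Theorem \ref{thm.upper}, with $\rr=0$, to its rational Malcev Lie algebra. This algebra acts by nilpotent operators on the module we constructed. Exponentiating and clearing denominators (see \cite[Ch.~5, 6]{Se}), we embed $\Gamma$ in a group of unitriangular integer matrices of size at most $C_pn^{\lfloor2(p+1)/5\rfloor}$.

\medskip
\item We prove Theorem \ref{thm.wide}, starting from the classical Malcev splitting (compare \cite{BM,Mo}). Let $\mathfrak l$ be a Levi subalgebra of $\g$, and let $\mathfrak h$ be a Cartan subalgebra of the centralizer of $\mathfrak l$ in $\s$. Then $\s=\mathfrak h+[\g,\s]$. There is a linear map $\phi:\s\to\operatorname{Der}\g$ that vanishes on $[\g,\s]$ and sends $X\in\mathfrak h$ to the semisimple part of $\ad X$. We have
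\[
\phi(\s)\ltimes\g=\rr\ltimes\n,\qquad\rr=\mathfrak l\oplus\phi(\s),\quad\n=\{X-\phi(X):X\in\s\},
\]
where $\n$ is nilpotent and $\rr$ is reductive and acts semisimply. This algebra has dimension at most $2n$. Moreover $[\n,\n]\subset[\s,\s]$, because for $X\in\mathfrak h$ the operator $\phi(X)$ is a polynomial in $\ad X$ without constant term.

Apply Theorem \ref{thm.map}, taking for $\n_1\supset\n_2\supset\cdots$ the lower central series of $[\n,\n]$. For $\Lambda=\n_1^*$, the module $V_\Lambda$ has dimension at most $Cn^C$, and it is faithful on $\n_1$ by \eqref{eq.faithful}. Add to it a faithful $\rr$-module of dimension $\dim\rr$ and the adjoint module of $(\rr\oplus\k\,\mathrm{id})\ltimes\n/\n_1$. The sum is faithful on $\rr\ltimes\n$, and hence on $\g$.
\end{enumerate}

\section{Construction of the cocycle of Proposition \ref{prop.cocycle}}\label{sec.cocycle}

In this section we work over $\Q$, and we put $j=q-1$ and $p=3j+2$. Goodwillie's results \cite{Go} exclude positively graded algebras when $q\ge2$, so the relations of $A$ must be inhomogeneous. This is the phenomenon behind Reiffen's counterexample to the Poincar\'e lemma \cite{Rf}. Our relations come from a nodal cubic.

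\subsection{The algebra and the cocycle}
Let $H$ be the $\Q[\theta]$-algebra generated by $u,v,s$ with the relations
\[
s^2=1,\qquad su=-us,\qquad sv=-vs,\qquad vu-uv=\theta-s.
\]
This is the simplest of the algebras of Crawley-Boevey and Holland \cite{CH}. Its trace is well known, but we include a proof.

\begin{lemma}
There is a $\Q[\theta]$-linear map $\tau:H\to\Q[\theta]$ that vanishes on commutators and satisfies $\tau(1)=1$ and $\tau(s)=\theta$.
\end{lemma}

\begin{proof}
For odd $M$, let $\kappa_m=m/M$ if $m$ is even and $\kappa_m=m/M-1$ if $m$ is odd. Since $\kappa_0=\kappa_M=0$, the formulas
\[
\theta=1/M,\qquad se_m=(-1)^me_m,\qquad ue_m=e_{m+1},\qquad ve_m=\kappa_me_{m-1},
\]
with $e_M=0$, define an $H$-module with basis $e_0,\dots,e_{M-1}$. The monomials $u^av^bs^c$ span $H$ over $\Q[\theta]$. For each parity of $m$, the $m$-th diagonal entry of such a monomial is a polynomial in $m/M$ and $1/M$. The sum of $m^l$ over the $m<M$ of a given parity is a polynomial in $M$ of degree $l+1$. So the trace of any element of $H$, divided by $M$, is a polynomial in $1/M$. This polynomial defines $\tau$.
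\end{proof}

Let $R=H^{\otimes j}[t]$, where the tensor product is taken over $\Q[\theta]$, and let $u_i,v_i,s_i$ be the generators of the $i$-th factor. We write $\tau:R\to\Q[\theta,t]$ for the product trace. Consider the central elements
\[
x=\theta t^2(1-t),\qquad y=\theta t(1-t)^2,
\]
which satisfy $(x+y)^3=\theta xy$. For $x_i=xu_i$ and $y_i=yv_i$ we get
\begin{equation}\label{eq.relation}
y_ix_i-x_iy_i=(x+y)^3-xys_i.
\end{equation}

Let $K$ be the subalgebra generated by the $s_i$, which is a product of copies of $\Q$. Let $J$ be the non-unital subalgebra generated by $Kx$, $Ky$ and all the $Kx_i$ and $Ky_i$. Then $J\subset\theta t(1-t)R$, and $K\oplus J$ is a subalgebra of $R$ having $J$ as an ideal. For $a,a'\in K\oplus J$, define
\[
\omega(a,a')=\text{the coefficient of $\theta^p$ in }\int_0^1\tau(a\,\partial_ta')\,dt.
\]
Every element of $K\oplus J$ takes the same value at $t=0$ and $t=1$, so $\omega$ is skew-symmetric. The Leibniz rule gives the cocycle identity. Also $\omega(\,\cdot\,,K)=0$, and $\omega(J^p,J)=0$ because $J\subset\theta R$. Hence $\omega$ induces a cyclic cocycle on the finite dimensional algebra
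\[
A=J/J^p.
\]

It is enough to find a cyclic cycle with $\omega(T_1)\ne0$ in $C(K\oplus J)$. To see this, map a chain $a_0[a_1|\dots|a_m]$ to
\[
\sum f_0a_0f_1\,[f_1a_1f_2|\dots|f_ma_mf_0],
\]
where $f_0,\dots,f_m$ run over the primitive idempotents of $K$, and discard the $K$-components of the entries in the bracket. This is the usual projection onto the normalized complex relative to $K$. Next, replace a leading entry $f_0$ by $1$, and reduce modulo $J^p$. The resulting map to $C(A^+)$ commutes with $b$ and $B$ and preserves the values of $\omega$.

\subsection{The cycle}
We use two standard facts from \cite[\S\S2.3, 3.2, 4.2, 4.3]{L}.
\begin{enumerate}[(a)]
\item On chains with entries in mutually commuting subalgebras, the shuffle product $\times$ is associative and graded commutative, $b$ is a derivation of it, and $B(\alpha\times B\alpha')=B\alpha\times B\alpha'$.
\item If $D$ is a finite product of polynomial rings, the Hochschild--Kostant--Rosenberg map $a_0[a_1|\dots|a_m]\mapsto\frac1{m!}a_0\,da_1\cdots da_m$ is a quasi-isomorphism of mixed complexes $(C(D),b,B)\to(\Omega_D,0,d)$. It takes $\times$ to $\wedge$.
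\end{enumerate}

For $S\subset\{1,\dots,j\}$, let $D_S$ be the ring obtained from $\Q[X,Y]$ by adjoining commuting involutions $s_i$ for $i\notin S$. It maps to $K\oplus J$ by $X\mapsto x$ and $Y\mapsto y$, and its image commutes with $x_i$ and $y_i$ for $i\in S$. Put
\[
P_i=(X+Y)^3-XYs_i,\qquad\beta_i=B(y_i[x_i])=1[y_i|x_i]-1[x_i|y_i].
\]
By \eqref{eq.relation}, $b\beta_i$ is the image of $-1[P_i]$. Consider the mixed complex $\mathcal M=\bigoplus_SC(D_S)\beta_S$, where $\beta_S$ is a symbol of degree $2|S|$ and
\[
b(\alpha\beta_S)=(b\alpha)\beta_S-\sum_{i\in S}(1[P_i]\times\alpha)\beta_{S\setminus i},\qquad
B(\alpha\beta_S)=(B\alpha)\beta_S.
\]
By (a), sending $\alpha\beta_S$ to the shuffle product of $\alpha$ and the $\beta_i$, $i\in S$, defines a morphism $\mathcal M\to C(K\oplus J)$. By (b) and filtration by $|S|$, there is a quasi-isomorphism from $\mathcal M$ to $\mathcal M'=\bigoplus_S\Omega_{D_S}\beta_S$, where
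\[
b(\alpha\beta_S)=-\sum_{i\in S}(dP_i\wedge\alpha)\beta_{S\setminus i},\qquad
B(\alpha\beta_S)=(d\alpha)\beta_S.
\]

Every polynomial $2$-form in two variables is exact. Thus, by descending induction on $|S|$, we can choose $1$-forms $\alpha_S\in\Omega^1_{D_S}$ such that
\begin{equation}\label{eq.recursion}
\alpha_{\{1,\dots,j\}}=X\,dY,\qquad
d\alpha_S=\sum_{i\notin S}dP_i\wedge\alpha_{S\cup i}\quad\text{for }|S|<j.
\end{equation}
The elements $\sum_{|S|=m-1}\alpha_S\beta_S$, for $m=1,\dots,q$, form a cyclic cycle in $\mathcal M'$. A quasi-isomorphism of mixed complexes induces an isomorphism in cyclic homology, so this cycle lifts to $\mathcal M$ up to a boundary. Let $(T_1,\dots,T_q)$ be the image of the lift in $C(K\oplus J)$. The $1$-form that corresponds to $T_1$ is
\begin{equation}\label{eq.T1}
\alpha_\emptyset+dg+\sum_ig_i\,dP_i,\qquad\text{for some }g\in D_\emptyset,\ g_i\in D_{\{i\}}.
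\end{equation}

\subsection{The value of the cocycle}
Apply $\tau$ to forms by replacing each product of $m$ distinct $s_i$ by $\theta^m$. Then $\omega(T_1)$ is the coefficient of $\theta^p$ in the integral of the image of \eqref{eq.T1} along the loop $\ell(t)=(x,y)$, $0\le t\le1$. We compute this integral for a real value $\theta>0$.

Let $P=(X+Y)^3-\theta XY$, which vanishes on $\ell$. If a form $\alpha$ does not involve $s_i$, then $\tau(dP_i\wedge\alpha)=dP\wedge\tau\alpha$. So only $\alpha_\emptyset$ contributes to the integral. The loop $\ell$ bounds the singular square $\Delta(\rho,t)=\rho\,\ell(t)$, $0\le\rho,t\le1$. Put
\[
I_m=\sum_{|S|=m}\int_\Delta P^m\,d(\tau\alpha_S).
\]
For $m<j$, equation \eqref{eq.recursion} and Stokes' theorem give
\[
I_m=\sum_{|S|=m+1}\int_\Delta d(P^{m+1})\wedge\tau\alpha_S=-I_{m+1}.
\]
Therefore
\[
\int_\ell\tau\alpha_\emptyset=I_0=\int_\Delta(-P)^j\,dX\wedge dY.
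\]
On $\Delta$ we have
\[
-P=\theta^3\rho^2(1-\rho)\,t^3(1-t)^3,\qquad
dX\wedge dY=-\theta^2\rho\,t^2(1-t)^2\,d\rho\wedge dt.
\]
Thus $I_0$ is a constant multiple of $\theta^{3j+2}=\theta^p$, and
\[
\omega(T_1)=-\int_0^1\rho^{2j+1}(1-\rho)^j\,d\rho\;\int_0^1t^p(1-t)^p\,dt\ne0.
\]
This proves Proposition \ref{prop.cocycle}.\qed

\begin{thebibliography}{BEdG}

\bibitem[Be]{Be} Y. Benoist, \emph{Une nilvari\'et\'e non affine}, J. Differential Geom. \textbf{41} (1995).

\bibitem[Bi]{Bi} G. Birkhoff, \emph{Representability of Lie algebras and Lie groups by matrices}, Ann. of Math. \textbf{38} (1937).

\bibitem[Bu]{Bu} D. Burde, \emph{On a refinement of Ado's theorem}, Arch. Math. \textbf{70} (1998).

\bibitem[BEdG]{BEdG} D. Burde, B. Eick and W. de Graaf, \emph{Computing faithful representations for nilpotent Lie algebras}, arXiv:0807.2345.

\bibitem[BM]{BM} D. Burde and W. Moens, \emph{Faithful Lie algebra modules and quotients of the universal enveloping algebra}, arXiv:1006.2062.

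\bibitem[CR1]{CR1} L. Cagliero and N. Rojas, \emph{A lower bound for faithful representations of nilpotent Lie algebras}, arXiv:1407.0226.

\bibitem[CR2]{CR2} L. Cagliero and N. Rojas, \emph{Minimal faithful representations of the free 2-step nilpotent Lie algebra of the rank $r$}, arXiv:2006.04676.

\bibitem[CH]{CH} W. Crawley-Boevey and M. Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. \textbf{92} (1998).

\bibitem[dG]{dG} W. de Graaf, \emph{Constructing faithful matrix representations of Lie algebras}, Proceedings of ISSAC 1997.

\bibitem[Go]{Go} T. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology \textbf{24} (1985).

\bibitem[KL]{KL} C. Kassel and J.-L. Loday, \emph{Extensions centrales d'alg\`ebres de Lie}, Ann. Inst. Fourier \textbf{32} (1982).

\bibitem[L]{L} J.-L. Loday, \emph{Cyclic homology}, 2nd ed., Grundlehren Math. Wiss. 301, Springer, 1998.

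\bibitem[LQ]{LQ} J.-L. Loday and D. Quillen, \emph{Cyclic homology and the Lie algebra homology of matrices}, Comment. Math. Helv. \textbf{59} (1984).

\bibitem[Mi]{Mi} J. Milnor, \emph{On fundamental groups of complete affinely flat manifolds}, Adv. Math. \textbf{25} (1977).

\bibitem[Mo]{Mo} W. Moens, \emph{Representing Lie algebras using approximations with nilpotent ideals}, J. Lie Theory \textbf{26} (2016).

\bibitem[Ni]{Ni} W. Nickel, \emph{Matrix representations for torsion-free nilpotent groups by Deep Thought}, J. Algebra \textbf{300} (2006).

\bibitem[Re]{Re} B. E. Reed, \emph{Representations of solvable Lie algebras}, Michigan Math. J. \textbf{16} (1969).

\bibitem[Rf]{Rf} H.-J. Reiffen, \emph{Das Lemma von Poincar\'e f\"ur holomorphe Differentialformen auf komplexen R\"aumen}, Math. Z. \textbf{101} (1967).

\bibitem[Sc]{Sc} J. Scheuneman, \emph{Affine structures on three-step nilpotent Lie algebras}, Proc. Amer. Math. Soc. \textbf{46} (1974).

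\bibitem[Se]{Se} D. Segal, \emph{Polycyclic groups}, Cambridge University Press, 1983.

\end{thebibliography}

\end{document}
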